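# A dimension-free Komlós–Major–Tusnády theorem and polylogarithmic strong approximation of multivariate empirical processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the partial sums of independent bounded random vectors with Gaussian partial sums so that the error in each direction is $O(\log n)$. The constant is universal: it depends neither on the dimension nor on the covariances. In $\mathbb R^m$ this gives the optimal Euclidean error $\sqrt{m\log n}+\log n$. We deduce that the unnormalized empirical process of any law on $\mathbb R^d$ is within $O((\log n)^d)$ of a Brownian bridge in probability, and within $O((\log n)^{d+1})$ of a Kiefer process almost surely. For $d\ge3$ the previous bounds were powers of $n$. We also prove a lower bound $(\log n)^{d-3/2}$.

## 1. Introduction

Komlós, Major and Tusnády (KMT) [14] coupled a random walk having exponential moments with a Gaussian walk to within $O(\log n)$. Sakhanenko [21] made the dependence on the law explicit. Waudby-Smith, Larsson and Ramdas [23] characterized the families of laws on $\mathbb R$ over which the approximation is uniform. We prove an approximation that is uniform over all laws on the unit ball, in all dimensions.

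Throughout, $L=\log(2n)$ and $|\cdot|$ is the Euclidean norm. The letters $C,c$ denote positive universal constants, and $C_d,c_d$ depend only on $d$.

### Previous results

**Sums of vectors.** Improving on Einmahl [12], Zaitsev obtained the rate $\log n$ in $\mathbb R^m$; see [24]. For identity covariances and laws in his class $\mathcal A_m(\tau)$, which contains the centered laws bounded by $c\tau$, the error is of order $\tau m^{23/4+\varepsilon}\log n$. His more general theorem requires consecutive blocks of summands to have covariances comparable to the identity. In his 2002 ICM lecture [24] he left open whether this condition is necessary. Without covariance conditions, the general bounds I know for partial sums are powers of $n$; see, for example, [18].

**Empirical processes.** Let $U_1,U_2,\dots$ be i.i.d. with law $P$ on $\mathbb R^d$ and distribution function $F$. Put
$$E_n(z)=\sum_{i\le n}\big(1\{U_i\le z\}-F(z)\big).$$
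A *$P$-bridge* is a centered Gaussian process $B$ with the covariance of $E_1$. The problem is to make $\|E_n-\sqrt nB\|_\infty$ small.

- For $d=1$ the optimal order is $\log n$ [14].
- For the uniform law on $[0,1]^2$, Tusnády [22] obtained $(\log n)^2$ and Castelle [6] obtained $(\log n)^{3/2}$.
- For $d\ge3$, all bounds I know are powers of $n$, even for the uniform law. Up to logarithms, Massart [16] and Rio [20] obtained $n^{1/2-1/(2d)}$ for the uniform law. Dedecker, Merlevède and Rio [11] obtained $n^{1/3}$ in every dimension, including for the sequential (Kiefer process) problem.
- Beck [4] proved the lower bound $(\log n)^{(d-1)/2}$. Castelle [6] conjectured that the true order for the uniform law is $(\log n)^{(d+1)/2}$.

### New results

**Theorem 1.** Let $X_1,\dots,X_n$ be independent centered random vectors in $\mathbb R^m$ with $|X_i|\le1$. They can be coupled with independent centered Gaussian vectors $Y_1,\dots,Y_n$, with $\operatorname{Cov}Y_i=\operatorname{Cov}X_i$, so that $\Delta_k=\sum_{i\le k}(X_i-Y_i)$ satisfies
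$$\mathbb E\,e^{t\langle u,\Delta_k\rangle}\le e^{Ct^2L}\qquad\text{for all }k\le n,\ |u|\le1,\ |t|\le c .$$

By a union bound, for every finite subset $\mathcal U$ of the unit ball and every $x\ge0$,
$$\mathbb P\Big(\max_{k\le n,\ u\in\mathcal U}|\langle u,\Delta_k\rangle|>C(L+\log|\mathcal U|+x)\Big)\le e^{-x}.\tag{1}$$

**Corollary 2.** Under the same coupling, with probability at least $1-e^{-x}$,
$$\max_{k\le n}|\Delta_k|\le C\big(\sqrt{m(L+x)}+L+x\big).$$
Hence $\|\max_k|\Delta_k|\|_{L^2}\le C(\sqrt{mL}+L)$. For $n\ge m^2$ this is sharp: there are i.i.d. summands for which every coupling has $\|\max_k|\Delta_k|\|_{L^2}\ge c(\sqrt{mL}+L)$.

Thus, for bounded summands, the rate $\log n$ needs no covariance condition.

**Theorem 3.** Let $P$ be any law on $\mathbb R^d$.

**(a)** There is a coupling with independent $P$-bridges $B_1,\dots,B_n$ such that, for all $x\ge0$,
$$\mathbb P\Big(\max_{k\le n}\Big\|E_k-\sum_{i\le k}B_i\Big\|_\infty>C_dL^d(L+x)\Big)\le e^{-x}.$$
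There is also a coupling of the infinite sequences with error $O((\log k)^{d+1})$ almost surely, uniformly in $P$ in the sense of [23].

**(b)** There is a coupling with a $P$-bridge $B$ such that
$$\mathbb P\big(\|E_n-\sqrt nB\|_\infty>C_dL^d\big)\le C_dL^{-d/4}.$$

**(c)** If $P$ is uniform on $[0,1]^d$ and $d\ge2$, then for every sequence of couplings,
$$\mathbb P\big(\|E_n-\sqrt nB\|_\infty\le c_dL^{d-3/2}\big)\to0 .$$

So the optimal error is polylogarithmic, with exponent between $d-3/2$ and $d$. Part (c) improves Beck's bound for $d\ge3$ and disproves Castelle's conjecture for $d\ge5$.

**Theorem 4.** Let $\mathcal F$ be a countable class of measurable $[-1,1]$-valued functions on a standard Borel space. Suppose its $L^2(Q)$ covering numbers are at most $(A/\varepsilon)^\nu$ for all laws $Q$ and all $\varepsilon\in(0,1]$, where $\nu>2$. For every law $P$, the sample can be coupled with the $P$-bridge $B$ indexed by $\mathcal F$ so that
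$$\mathbb E\sup_{f\in\mathcal F}\Big|\frac1{\sqrt n}\sum_{i\le n}(f(U_i)-Pf)-B(f)\Big|\le C(A,\nu)\,n^{-1/\nu}L .$$

For comparison, the Gaussian rate for general VC-type classes in [7] is $n^{-1/(6+2\nu)}$, up to logarithms.

Theorem 1 does not cover unbounded summands, which [7, 21, 24] allow. The exact exponent in Theorem 3 remains open. Castelle's bounds are better than ours for the uniform law on the square and for the sequential problem on the line.

### Method

Lemma 7 replaces the dyadic decomposition of time by a spectral decomposition adapted to an arbitrary sequence of vectors. With it we show that a Gaussian vector can absorb a sparse Bernoulli vector of comparable variance, at cost $O(1)$ in each direction. We then build random signs from $O(L)$ sparse increments, so that the Gaussian produced from one increment absorbs the next. Only a fraction of each Gaussian is passed on, and hypercontractivity makes the errors add as if they were independent. Symmetrization then handles general vectors.

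Several ingredients have precedents. Transport bounds obtained by integration by parts along a path of laws appear in [13, 15], and Chatterjee [8] proved KMT for the simple random walk using Stein kernels. Replacement in stages, with a gain from matching third moments, is used by Sakhanenko, Einmahl and Zaitsev. The form of Theorem 1 and the matrix in Lemma 7 were suggested by vector balancing [1, 3]. The dyadic factorization in Section 8 is standard in discrepancy theory [17].

## 2. Tools

Products of vectors are coordinatewise, $Z$ is a standard Gaussian vector, and $\varphi$ is the standard normal density. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_{HS}$ is the Hilbert–Schmidt norm. Couplings with a common marginal are combined by the gluing lemma.

Diagonalization gives
$$\mathbb E\,e^{\langle Z,MZ\rangle-\operatorname{tr}M}\le e^{2\|M\|_{HS}^2}\qquad(M\text{ symmetric},\ \|M\|\le\tfrac14).\tag{2}$$
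If $\zeta$ has independent coordinates with $\mathbb Ee^{t\zeta_i}\le e^{K^2t^2/2}$ for all $t$, then
$$\mathbb E\,e^{|M\zeta|^2}=\mathbb E\,e^{\sqrt2\langle Z,M\zeta\rangle}\le\mathbb E\,e^{K^2|M^TZ|^2}\le e^{2K^2\|M\|_{HS}^2}\qquad(K\|M\|\le\tfrac12).\tag{3}$$

We use two hypercontractive inequalities.

- **Nelson [19].** If $\mathcal O_\rho h(y)=\mathbb Eh(\rho y+\sqrt{1-\rho^2}Z)$ and $\rho^2\le1/3$, then $\|\mathcal O_\rho h\|_4\le\|h\|_2$ under Gaussian measure.
- **Bonami [5].** If $h$ is a function on $\{\pm1\}^n$ with Fourier–Walsh coefficients $\hat h(S)$, then $\|h\|_p^2\le\sum_S(p-1)^{|S|}\hat h(S)^2$ for $p\ge2$.

Norms on $\{\pm1\}^n$ refer to the uniform measure.

**Lemma 5.** Let $R\subset\{1,\dots,n\}$ contain each index independently with probability $r\in(0,1]$. Suppose $h_R(\sigma)$ depends only on $(\sigma_i)_{i\in R}$. Then $\|\mathbb E_Rh_R\|_{1/r}^2\le\mathbb E_R\|h_R\|_2^2$.

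*Proof.* We have $\hat h_R(S)=0$ unless $S\subset R$. By Cauchy–Schwarz, $(\mathbb E_R\hat h_R(S))^2\le r^{|S|}\,\mathbb E_R\hat h_R(S)^2$. Apply Bonami's inequality with $p=1+1/r$. ∎

**Lemma 6.** Let $(\mu_s)_{0\le s\le s_1}$ be a weakly continuous path of laws on $\mathbb R^n$. Let $(Y_s,V_s)$ be random pairs, with law measurable in $s$, such that $Y_s\sim\mu_s$ and $\sup_s\mathbb E|V_s|^2<\infty$. Suppose that for a bounded weight $w_s>0$ and all $\Phi\in C_c^\infty$,
$$\frac d{ds}\int\Phi\,d\mu_s=w_s\,\mathbb E\langle V_s,\nabla\Phi(Y_s)\rangle$$
in the sense of distributions. Put $W=\int w_s\,ds$. Then there is a coupling $(\Gamma_0,\Gamma_{s_1})$ of $\mu_0$ and $\mu_{s_1}$ such that, for all $a\in\mathbb R^n$,
$$\mathbb E\,e^{\langle a,\Gamma_{s_1}-\Gamma_0\rangle}\le\int\frac{w_s}W\,\mathbb E\,e^{W\langle a,V_s\rangle}\,ds.$$

*Proof.* The path solves the continuity equation with the square-integrable velocity $\beta_s(y)=w_s\mathbb E[V_s\mid Y_s=y]$. The superposition principle [2, Theorem 8.2.1] gives a random absolutely continuous curve with $\Gamma_s\sim\mu_s$ for all $s$ and $\dot\Gamma_s=\beta_s(\Gamma_s)$ for almost every $s$. Apply Jensen's inequality to the probability measure $w_s\,ds/W$, and then to the conditional expectation. ∎

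## 3. Scales

In Sections 3–6 we fix deterministic vectors $v_1,\dots,v_n$ with $|v_i|\le1$. A **test vector** is an element of $\mathbb R^n$ of the form
$$f=\big(\langle u,v_i\rangle1_{i\le k}\big)_{i\le n},\qquad|u|\le1,\quad0\le k\le n.$$
Note that $|f|^2\le n$. The restriction of $f$ to a set $R$ of indices is a test vector for the subsequence $(v_i)_{i\in R}$. None of the couplings below depends on $f$.

**Lemma 7.** There are mutually orthogonal projections $\Pi_0,\dots,\Pi_J$ on $\mathbb R^n$, with sum $I$ and $J=\lceil\log_2n\rceil$, with the following property. Writing $x^\alpha=\Pi_\alpha x$, every basis vector $e_i$ and every test vector $f$ satisfy
$$|e_i^\alpha|\le2\cdot2^{-\alpha/2},\qquad|f^\alpha|\le3\cdot2^{\alpha/2}.$$
Consequently $|x^\alpha|_\infty\le2\cdot2^{-\alpha/2}|x^\alpha|$ for all $x$, and $|f^\alpha|_\infty\le6$.

*Proof.* Let $A$ be lower triangular, with $A_{ij}=\langle v_i,v_j\rangle$ for $j<i$ and $A_{ii}=|v_i|^2/2$. Then $\|A\|\le n$. For $x\in\mathbb R^n$ put $s_k=\sum_{i\le k}x_iv_i$. We have
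$$(Ax)_i=\tfrac12\langle v_i,s_{i-1}+s_i\rangle,\qquad|s_k|^2=2\sum_{i\le k}x_i(Ax)_i .$$
Therefore
$$|Ax|_\infty^2\le\max_k|s_k|^2\le2|x|\,|Ax|.\tag{4}$$
Reversing the order of the indices gives $|\sum_{i\ge k}x_iv_i|^2\le2|x|\,|A^Tx|$. An initial sum is a difference of two such sums, so
$$\langle f,x\rangle^2\le8|x|\,|A^Tx|.\tag{5}$$

Let $\Pi_0$ be the spectral projection of $(AA^T)^{1/2}$ for $[0,1]$. For $\alpha\ge1$, let $\Pi_\alpha$ be the one for $(2^{\alpha-1},2^\alpha]$.

If $x$ is in the range of $\Pi_\alpha$, then $|A^Tx|\le2^\alpha|x|$, and (5) gives the bound on $|f^\alpha|$. If $y$ is in that range and $\alpha\ge1$, then $y=Ax$ for some $x$ with $|x|\le2^{1-\alpha}|y|$. By (4), $|y|_\infty^2\le4\cdot2^{-\alpha}|y|^2$, which is the bound on $|e_i^\alpha|$. For $\alpha=0$ that bound is trivial. ∎

Directional derivatives commute. Expanding $e_i=\sum_\alpha e_i^\alpha$ and sorting the scales gives
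$$\partial_i^2=\sum_{\alpha\le\beta}n_{\alpha\beta}\,\partial_{e_i^\alpha}\partial_{e_i^\beta},\qquad
\partial_i^3=\sum_{\alpha\le\beta\le\gamma}n_{\alpha\beta\gamma}\,\partial_{e_i^\alpha}\partial_{e_i^\beta}\partial_{e_i^\gamma},\tag{6}$$
with multiplicities between $1$ and $6$. We will always move mass in the direction with the smallest index, and integrate the other derivatives by parts.

## 4. Two Gaussian lemmas

**Lemma 8.** For each test vector $f$ there is a matrix $M_f$ with $\|M_f\|\le C$ and $\|M_f\|_{HS}^2\le CL$ such that the following holds. For each $\xi\in[-1,1]^n$ there is a coupling of $G\sim N(0,I+\operatorname{diag}\xi)$ and $G'\sim N(0,I)$ with
$$\mathbb E\,e^{t\langle f,G-G'\rangle}\le e^{t^2|M_f^T\xi|^2/2}\qquad\text{for all }f\text{ and }t.$$

*Proof.* Take $Z$ independent of $G$, and put $Y_s=sZ+\sqrt{1-s^2}\,G$ for $s\in[0,1]$. By (6) and Gaussian integration by parts,
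$$\frac d{ds}\mathbb E\Phi(Y_s)=-s\sum_i\xi_i\,\mathbb E\partial_i^2\Phi(Y_s)=\mathbb E\langle V,\nabla\Phi(Y_s)\rangle,$$
where $V=-\sum_i\xi_i\sum_{\alpha\le\beta}n_{\alpha\beta}\langle e_i^\beta,Z\rangle e_i^\alpha$. Thus $\langle f,V\rangle=-\langle\xi,M_fZ\rangle$, with
$$M_fz=\sum_{\alpha\le\beta}n_{\alpha\beta}\,f^\alpha z^\beta .$$
Lemma 6 gives the coupling. It remains to bound the norms of $M_f$.

Row $i$ of $M_f$ is the orthogonal sum $\sum_\beta\big(\sum_{\alpha\le\beta}n_{\alpha\beta}f^\alpha(i)\big)e_i^\beta$. Hence
$$\|M_f\|_{HS}^2\le C\sum_\beta2^{-\beta}\Big(\sum_{\alpha\le\beta}|f^\alpha|\Big)^2\le C(J+1).$$

For the operator norm, fix $h\ge0$ and put $y_\alpha=f^\alpha z^{\alpha+h}$. Lemma 7 gives
$$|y_\alpha|_1\le C2^{\alpha/2}|z^{\alpha+h}|,\qquad|y_\alpha|_\infty\le C2^{-(\alpha+h)/2}|z^{\alpha+h}|.$$
So for $\alpha\le\alpha'$,
$$|\langle y_\alpha,y_{\alpha'}\rangle|\le C2^{-h/2}\,2^{-(\alpha'-\alpha)/2}\,|z^{\alpha+h}|\,|z^{\alpha'+h}|.$$
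It follows that $|\sum_\alpha y_\alpha|\le C2^{-h/4}|z|$. Since $n_{\alpha,\alpha+h}$ depends only on $h$, summing over $h$ gives $\|M_f\|\le C$. ∎

The next lemma has no factor $L$. This is what will make each absorption step cost $O(1)$.

Call a signed measure $\lambda$ on $\mathbb R$ **admissible** if it integrates $1,z,z^2$ to zero and
$$|\lambda|(\{|z|\ge x\})\le C_0(1+x)\varphi(x)\qquad(x\ge0).$$
Here $C_0$ is a universal constant, large enough for the measures in Section 5. Write $y^{i\to z}$ for the vector $y$ with its $i$th coordinate replaced by $z$.

**Lemma 9.** For each test vector $f$ there is a linear map $\mathcal T_f$ from $\mathbb R^n$ to a Euclidean space, with $\|\mathcal T_f\|_{HS}\le C$, such that the following holds. Let $\lambda_1,\dots,\lambda_n$ be admissible, and put $\kappa_i=\int z^3d\lambda_i$. There is a square-integrable random vector $V=V(Z)$ with
$$\sum_i\mathbb E\int\Phi(Z^{i\to z})\,\lambda_i(dz)=\mathbb E\langle V,\nabla\Phi(Z)\rangle\qquad(\Phi\in C_c^\infty),\tag{7}$$
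and, for all test vectors $f$ and all $|t|\le c$,
$$\mathbb E\,e^{t\langle f,V\rangle}\le\exp\big(Ct^2(1+|\mathcal T_f\kappa|^2)\big).\tag{8}$$

*Proof.* **Construction.** Put
$$h_{1,i}(x)=\lambda_i((x,\infty)),\qquad h_{2,i}(x)=\int_x^\infty h_{1,i},\qquad h_{3,i}(x)=\int_x^\infty h_{2,i}.$$
Because of the vanishing moments, each of these equals minus the corresponding integral over $(-\infty,x]$. Integrating the tail bound from the nearer end of the line gives
$$|h_{1,i}(x)|\le C(1+|x|)\varphi(x),\qquad|h_{2,i}(x)|+|h_{3,i}(x)|\le C\varphi(x).$$
Let $\xi_{k,i}=h_{k,i}(Z_i)/\varphi(Z_i)$. Then:

- $\xi_{1,i}$ is centered and subgaussian;
- $\xi_{2,i}$ is centered and bounded;
- $\xi_{3,i}$ is bounded, with mean $\kappa_i/6$.

Three integrations by parts show that the left side of (7) is $\sum_i\mathbb E\,\xi_{3,i}\,\partial_i^3\Phi(Z)$. For $\Psi\in C_c^\infty$, two integrations by parts give $\mathbb E\,\xi_{3,i}\,\partial_j\partial_l\Psi(Z)=\mathbb E\,W_{ijl}\Psi(Z)$, where $W_{ijl}=W_{ilj}$ and
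$$W_{iii}=\xi_{1,i},\qquad W_{iij}=\xi_{2,i}Z_j,\qquad W_{ijl}=\xi_{3,i}(Z_jZ_l-\delta_{jl})\qquad(j,l\ne i).$$
By (6), identity (7) holds with
$$V=\sum_i\sum_{\alpha\le\beta\le\gamma}n_{\alpha\beta\gamma}\,e_i^\alpha\sum_{j,l}e_i^\beta(j)\,e_i^\gamma(l)\,W_{ijl}.$$
Thus $\langle f,V\rangle=\sum_{i,j,l}T_i(j,l)W_{ijl}$, where $T_i$ is the symmetric part of the matrix
$$\sum_{\alpha\le\beta\le\gamma}n_{\alpha\beta\gamma}\,f^\alpha(i)\,e_i^\beta(e_i^\gamma)^T .$$
Define $\mathcal T_fx=\sum_ix_iT_i$. We give the target space the Hilbert–Schmidt norm, and write this norm as $|\mathcal T_fx|$.

**Deterministic bounds.** By Lemma 7,
$$\|\mathcal T_f\|_{HS}=\Big(\sum_i\|T_i\|_{HS}^2\Big)^{1/2}\le C\sum_{\alpha\le\beta\le\gamma}2^{(\alpha-\beta-\gamma)/2}\le C.\tag{9}$$
For unit vectors $y,z$,
$$\sum_{\alpha\le\beta\le\gamma}\sum_i|f^\alpha(i)y^\beta(i)z^\gamma(i)|\le\sum_{\alpha\le\beta\le\gamma}|f^\alpha|\,|y^\beta|\,|z^\gamma|_\infty\le C\sum_{\beta\le\gamma}2^{(\beta-\gamma)/2}|y^\beta||z^\gamma|\le C.$$
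So the operator norm of the matrix $\mathcal T_fx$ satisfies
$$\|\mathcal T_fx\|\le C|x|_\infty.\tag{10}$$

**Exponential moments.** Split $\langle f,V\rangle=S_1+S_2+S_3$ according to the three forms of $W_{ijl}$. By Hölder's inequality it suffices to prove (8) for each term.

The term $S_1=\sum_iT_i(i,i)\xi_{1,i}$ is subgaussian by (9).

For the other two, let $A$ be an independent, uniformly random subset of the indices. Then
$$S_2=8\,\mathbb E_A\sum_{i\in A,\ j\notin A}T_i(i,j)\,\xi_{2,i}Z_j .$$
Apply Jensen's inequality in $A$, integrate over $(Z_j)_{j\notin A}$, and use (3) and (9). This gives $\mathbb Ee^{tS_2}\le e^{Ct^2}$ for $|t|\le c$.

Finally, put $\zeta_i=\xi_{3,i}1_{i\in A}$. Then
$$S_3=\mathbb E_A\sum_{j,l\notin A}(8-4\delta_{jl})\,(\mathcal T_f\zeta)_{jl}\,(Z_jZ_l-\delta_{jl}).$$
Given $A$ and $(Z_i)_{i\in A}$, the sum is a centered Gaussian quadratic form. Its matrix has operator norm at most $C$ by (10), and Hilbert–Schmidt norm at most $8|\mathcal T_f\zeta|$. Jensen's inequality and (2) give
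$$\mathbb Ee^{tS_3}\le\mathbb E\exp(Ct^2|\mathcal T_f\zeta|^2)\qquad(|t|\le c).$$
The $\zeta_i$ are independent and bounded, with means $\kappa_i/12$. Now use $|\mathcal T_f\zeta|^2\le2|\mathcal T_f(\zeta-\mathbb E\zeta)|^2+|\mathcal T_f\kappa|^2$, together with (3) and (9). ∎

## 5. Absorbing a sparse Bernoulli vector

**Proposition 10.** Let $0<q\le1/4$ and $\tau=q/8$. For each $\sigma\in\{\pm1\}^n$ there is a law $\mathbb P^\sigma$ of a triple $(\theta,H,G)$ of vectors in $\mathbb R^n$ such that:

- $\theta$ has independent Bernoulli$(q)$ coordinates;
- $H$ and $G$ are standard Gaussian, and $H$ is independent of $\theta$;
- the vector $D=\sigma(\theta-q)+\sqrt\tau H-\sqrt{q(1-q)+\tau}\,G$ satisfies, for all test vectors $f$ and all $|t|\le c$,
$$\big\|\sigma\mapsto\mathbb E^\sigma e^{t\langle f,D\rangle}\big\|_{1/q}\le e^{Ct^2}.$$

*Proof.* **A path of laws on $\mathbb R$.** Define
$$\nu_{p,r}=p\,N(1,\tau)+(1-p-r)\,\delta_0+r\,N(\mu,b^2),$$
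$$\mu=\frac{q-p}r,\qquad b^2=\frac{\tau(1-p)+(q-p)(1-\mu)}r .$$
Its first two moments are $q$ and $q+\tau$, for all $p,r$. Move $(p,r)$ at unit speed along the three segments
$$(q,1-q)\to(q,q)\to(0,q)\to(0,1).$$
The initial law is that of $\theta_1+\sqrt\tau H_1$. The final law is $N(q,\,q(1-q)+\tau)$. Along the path,
$$r\ge q,\qquad0\le\mu\le q/r,\qquad\tfrac3{32}q\le rb^2\le\tfrac98q.\tag{11}$$

At a given time, let $\lambda$ be the time derivative of $\nu_{p,r}$, expressed in the coordinate $z=(x-\mu)/b$. It integrates $1,z,z^2$ to zero. The atom sits at $z_0=-\mu/b$, and $|z_0|\le4\sqrt{q/r}\le4$ by (11).

On the first and third segments,
$$\pm\lambda=\big(1+c_1z+c_2(z^2-1)\big)\varphi(z)\,dz-\delta_{z_0}.$$
The vanishing moments force $c_1=z_0$ and $c_2=(z_0^2-1)/2$. The third moment of this measure is $3z_0-z_0^3$.

On the second segment $r=q$, and
$$-\lambda=N\big((1-\mu)/b,\ \tau/b^2\big)-\delta_{z_0}+\big(c_1z+c_2(z^2-1)\big)\varphi(z)\,dz.$$
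By (11), the normal law here has mean in $[0,4]$ and variance at most $1/3$. The vanishing moments again force $|c_1|,|c_2|\le C$.

So on all three segments $\lambda$ is admissible, and its third moment $\kappa$ satisfies $\kappa^2\le Cq/r$.

**The product path.** Let $Y$ have independent coordinates with $\sigma_iY_i\sim\nu_{p,r}$. Let $R$ be the set of indices drawn from the third component of the mixture. For $i\in R$ write $Y_i=\sigma_i\mu+bZ_i$. Let $\lambda_i$ be the image of $\lambda$ under $z\mapsto\sigma_iz$; its third moment is $\sigma_i\kappa$. Then
$$\frac d{ds}\mathbb E\Phi(Y)=\sum_i\mathbb E\int\Phi(Y^{i\to\sigma_i\mu+bz})\,\lambda_i(dz)=\frac1r\,\mathbb E\sum_{i\in R}\int\Phi(Y^{i\to\sigma_i\mu+bz})\,\lambda_i(dz).$$
The second equality holds because the $i$th integral is independent of the event $\{i\in R\}$.

Condition on $R$ and on $(Y_i)_{i\notin R}$, and apply Lemma 9 to the subsequence $(v_i)_{i\in R}$. Extend the resulting vector $V$ by zero. We get
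$$\frac d{ds}\mathbb E\Phi(Y)=\frac br\,\mathbb E\langle V,\nabla\Phi(Y)\rangle$$
and, for $|t|\le c$,
$$\mathbb Ee^{t\langle f,V\rangle}\le e^{Ct^2}\,\mathbb E_R\exp\Big(Ct^2\,\frac qr\,|\mathcal T_{f,R}\,\sigma_R|^2\Big)\le e^{Ct^2}\big(\mathbb E_Rh_R(\sigma)\big)^{q/r}.$$
Here $\mathcal T_{f,R}$ is the map of Lemma 9 for the subsequence, and $h_R(\sigma)=\exp(Ct^2|\mathcal T_{f,R}\,\sigma_R|^2)$. The last step uses $q/r\le1$.

The map $\mathcal T_{f,R}$ does not depend on $\sigma$. So (3) gives $\|h_R\|_2\le e^{Ct^2}$ for $|t|\le c$, and Lemma 5 gives
$$\big\|\sigma\mapsto\mathbb Ee^{t\langle f,V\rangle}\big\|_{1/q}\le e^{Ct^2}\,\|\mathbb E_Rh_R\|_{1/r}^{q/r}\le e^{C't^2}.$$
By (11), the total weight is
$$W=\int\frac br\,ds\le C+C\int_q^1\sqrt q\,r^{-3/2}\,dr\le C .$$

Apply Lemma 6 for each $\sigma$, and then Minkowski's inequality in $L^{1/q}$. The endpoints of the path are the laws of $\sigma\theta+\sqrt\tau H$ and $\sigma q+\sqrt{q(1-q)+\tau}\,G$. Sampling $(\theta,H)$ conditionally on the first endpoint completes the construction. ∎

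## 6. Random signs

**Proposition 11.** There is $\eta\in[0,1/2]$, depending only on $n$, with the following property. One can couple two uniform sign vectors $\varepsilon,\sigma$ and a standard Gaussian vector $g$ so that $g$ is independent of $\sigma$ and
$$\mathbb E\exp\Big(t\big\langle f,\ \varepsilon-\eta\sigma-\sqrt{1-\eta^2}\,g\big\rangle\Big)\le e^{Ct^2L}$$
for all test vectors $f$ and all $|t|\le c$.

*Proof.* Let $K=\lceil\log_2(2n)\rceil$ and $\eta_K=1$. For $0\le k<K$ put
$$q_k=2^{-k-2},\qquad\eta_k=(1-2q_k)\eta_{k+1},\qquad a_k^2=\tfrac12\eta_{k+1}^2q_k,$$
$$b_k^2=a_k^2+4\eta_{k+1}^2q_k(1-q_k)=a_k^2+\eta_{k+1}^2-\eta_k^2 .$$
Then $\eta:=\eta_0\le1/2$. For $k\le K-2$ we have $b_{k+1}^2\ge\frac32\eta_{k+1}^2q_k$. So $\rho_k=a_k/b_{k+1}$ satisfies $\rho_k^2\le1/3$. Put $\rho_{K-1}=0$. Let $\mathbb P_k^\sigma$ be the law from Proposition 10 with $q=q_k$.

**Construction.** Take a uniform sign vector $\sigma_0$ and standard Gaussian vectors $G_0,W_0,\dots,W_{K-1}$, all independent. Given the construction up to $(\sigma_k,G_k)$, draw $(\theta_k,H_k)$ from $\mathbb P_k^{\sigma_k}(\,\cdot\mid G=G_k)$ using fresh randomness. Set
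$$\sigma_{k+1}=\sigma_k(1-2\theta_k),\qquad G_{k+1}=\rho_kH_k+\sqrt{1-\rho_k^2}\,W_k .$$
By induction, $\sigma_k$ is uniform and $G_k$ is a standard Gaussian independent of $\sigma_k$. Indeed, given $\sigma_k$, the triple $(\theta_k,H_k,G_k)$ then has law $\mathbb P_k^{\sigma_k}$, under which $H_k$ is independent of $\theta_k$.

Let $D_k$ be the error vector of Proposition 10 at step $k$. Then
$$2\eta_{k+1}D_k=\eta_k\sigma_k-\eta_{k+1}\sigma_{k+1}+a_kH_k-b_kG_k .$$
Write $a=a_{K-1}$, so that $a^2\le1/n$. Summing over $k$ gives
$$\sum_{k<K}2\eta_{k+1}D_k=\eta\sigma_0-\sigma_K+aH_{K-1}-\Gamma,\qquad\Gamma=b_0G_0+\sum_{k\le K-2}\sqrt{b_{k+1}^2-a_k^2}\;W_k .$$
The vector $\Gamma$ is independent of $\sigma_0$ and has law $N(0,(1-\eta^2+a^2)I)$.

Take $\varepsilon=\sigma_K$, $\sigma=\sigma_0$ and $g=-\Gamma/\sqrt{1-\eta^2+a^2}$. Then
$$\varepsilon-\eta\sigma-\sqrt{1-\eta^2}\,g=-\sum_{k<K}2\eta_{k+1}D_k+aH_{K-1}+a'g,\qquad0\le a'\le a.$$
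Paired with $f$, each of the last two terms is a centered Gaussian of variance at most $1$. Put $\Lambda_k=2t\eta_{k+1}\langle f,D_k\rangle$. By Hölder's inequality it remains to show that $\mathbb E\exp(\sum_k\Lambda_k)\le e^{CKt^2}$ for $|t|\le c$.

**Adding the errors.** The pairs $(\sigma_k,G_k)$ form a Markov chain. For $s\in\{\pm1\}^n$ define
$$h_k(s,y)=\mathbb E\big[e^{\Lambda_k+\dots+\Lambda_{K-1}}\mid\sigma_k=s,\ G_k=y\big],$$
$$N_k(s)=\|h_k(s,\cdot)\|_2^4,\qquad\Psi_k(s)=\mathbb E_k^s\,e^{4\Lambda_k},$$
where the norm is Gaussian and $h_K=N_K=1$. By construction,
$$h_k(s,G)=\mathbb E_k^s\big[e^{\Lambda_k}\,\bar h\mid G\big],\qquad\bar h=\big(\mathcal O_{\rho_k}h_{k+1}(s(1-2\theta),\cdot)\big)(H).$$
Apply conditional Jensen and Cauchy–Schwarz. Then apply Nelson's inequality, using that $H$ is independent of $\theta$. This gives
$$N_k(s)\le\Psi_k(s)\,\mathbb E_k^s\,\bar h^4\le\Psi_k(s)\,\mathbb E_\theta N_{k+1}\big(s(1-2\theta)\big).$$

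Let $(\sigma_k')$ be the chain that starts uniformly and, at step $k$, flips each coordinate independently with probability $q_k$. Each $\sigma'_k$ is uniform, and $\sum_kq_k\le1$. Iterating the last inequality, and then using Hölder's inequality and Proposition 10, we obtain
$$\big(\mathbb Ee^{\sum_k\Lambda_k}\big)^4\le\mathbb EN_0(\sigma_0)\le\mathbb E\prod_{k<K}\Psi_k(\sigma_k')\le\prod_{k<K}\|\Psi_k\|_{1/q_k}\le e^{CKt^2}.\qquad∎$$

## 7. Proof of Theorem 1

For a random sequence $D=(D_1,\dots,D_n)$ in $\mathbb R^m$, let $[D]$ be the infimum of all $a>0$ such that
$$\mathbb E\exp\big(t\langle u,D_1+\dots+D_k\rangle/a\big)\le e^{t^2L}\qquad(k\le n,\ |u|\le1,\ |t|\le1).$$
This quantity is homogeneous and has three further properties.

- It satisfies the triangle inequality, by convexity.
- If $D$ and $D'$ are independent, then $[D+D']^2\le[D]^2+[D']^2$.
- An upper bound on it passes to weak limits, because the integrand is continuous and nonnegative.

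We must find a coupling with $[X-Y]\le C$. We may assume that each $X_i$ takes finitely many values. To see this, replace $X_i$ by its conditional expectations on increasingly fine finite partitions of the ball, and take a weak limit of the couplings.

**Lemma 12.** Let $V_1,\dots,V_n$ be independent, finitely valued random vectors with $|V_i|\le1$. Let $g$ be a standard Gaussian vector in $\mathbb R^n$, independent of $V$. One can construct a sequence $Y'$ of independent Gaussians $Y_i'\sim N(0,\mathbb EV_iV_i^T)$ such that $Y'$ is independent of $V$ and $[(g_iV_i)_i-Y']\le C$.

*Proof.* Fix $N$. Let $\mathbf V=(V_{i,j})_{i\le n,\,j\le2^N}$ have independent entries, with $V_{i,j}$ distributed as $V_i$ and $V_{i,1}=V_i$. We construct sequences $W^0,\dots,W^N$. Given $\mathbf V$, the entries of $W^l$ will be independent centered Gaussians with covariances
$$2^{-l}\sum_{j\le2^l}V_{i,j}V_{i,j}^T .$$

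To couple levels $l$ and $l+1$, take independent fair signs $\epsilon_{i,j}$ for $j\le2^l$. Form $\tilde{\mathbf V}$ by swapping $V_{i,j}$ with $V_{i,j+2^l}$ whenever $\epsilon_{i,j}=-1$. Then $\epsilon$ is independent of $\tilde{\mathbf V}$. Put $\xi_{i,j}=\epsilon_{i,j}$ and $\xi_{i,j+2^l}=-\epsilon_{i,j}$.

Given $(\tilde{\mathbf V},\epsilon)$, apply Lemma 8 with this $\xi$ to the $n2^{l+1}$ vectors $\tilde V_{i,j}$, $j\le 2^{l+1}$, in lexicographic order. Set
$$W_i^l=2^{-(l+1)/2}\sum_jG_{i,j}\tilde V_{i,j},\qquad W_i^{l+1}=2^{-(l+1)/2}\sum_jG'_{i,j}\tilde V_{i,j}.$$
These have the required conditional laws, because $1+\xi$ equals $2$ on the entries that originally had $j\le2^l$ and vanishes on the others.

The vector $\xi$ is the image of $\epsilon$ under a linear map of norm $\sqrt2$. Averaging the bound of Lemma 8 over $\epsilon$ by (3) gives
$$[W^l-W^{l+1}]\le C2^{-l/2}\sqrt{1+l}.$$
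Glue these couplings conditionally on $\mathbf V$, starting from $W^0=(g_iV_i)_i$. Then $[W^0-W^N]\le C$.

By the law of large numbers, the conditional covariances of $W^N$ converge to the constants $\mathbb EV_iV_i^T$. Hence $(V,W^N)$ converges in law to an independent pair $(V,Y')$. Take a subsequential weak limit of $(V,g,W^N)$. ∎

Now let $\mathsf d$ be the infimum of $[X-Y]$ over all couplings. It is finite, as the independent coupling shows.

Take independent copies $X',X''$ of the sequence $X$, and put
$$A_i=\tfrac12(X_i'+X_i''),\qquad V_i=\tfrac12(X_i'-X_i'').$$
Given $(X',X'')$, take $(\varepsilon,\sigma,g)$ from Proposition 11 for the vectors $V_i$. Set
$$X_i=A_i+\varepsilon_iV_i,\qquad X_i^\pm=A_i\pm\sigma_iV_i .$$
The sequence $X$ has the required law. The sequences $X^+$ and $X^-$ are independent, and each has that same law. Moreover,
$$A_i+\eta\sigma_iV_i=\tfrac{1+\eta}2X_i^++\tfrac{1-\eta}2X_i^- .$$

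The vector $g$ is independent of $(X',X'',\sigma)$. Draw $Y'$ from its conditional law given $(V,g)$ in Lemma 12. Then $Y'$ is independent of $(X',X'',\sigma)$, and hence of $(X^+,X^-)$. Also $\operatorname{Cov}Y_i'=\frac12\operatorname{Cov}X_i$. Proposition 11 and Lemma 12 give
$$\Big[X-\tfrac{1+\eta}2X^+-\tfrac{1-\eta}2X^--\sqrt{1-\eta^2}\,Y'\Big]\le C .$$

Couple $X^\pm$ almost optimally with Gaussian sequences $Y^\pm$, in such a way that $(X^+,Y^+)$, $(X^-,Y^-)$ and $Y'$ are independent. The sequence
$$Y=\tfrac{1+\eta}2Y^++\tfrac{1-\eta}2Y^-+\sqrt{1-\eta^2}\,Y'$$
has the required Gaussian law, since $\frac{1+\eta^2}2+\frac{1-\eta^2}2=1$. Therefore
$$\mathsf d\le C+\sqrt{\tfrac{1+\eta^2}2}\;\mathsf d\le C+\sqrt{5/8}\;\mathsf d .$$
So $\mathsf d$ is bounded by a universal constant. ∎

## 8. Applications

### Proof of Corollary 2

**Upper bound.** Let $\Gamma\sim N(0,I_m/(8m))$, so that $\mathbb P(|\Gamma|\le\frac12)\ge\frac12$. For $|a|\le\frac12$, shifting $\Gamma$ by $a$ and using symmetry gives
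$$\mathbb E\big[e^{\langle\Gamma,y\rangle};|\Gamma|\le1\big]\ge\mathbb E\big[e^{\langle\Gamma+a,y\rangle-8m\langle a,\Gamma\rangle-4m|a|^2};|\Gamma|\le\tfrac12\big]\ge\tfrac12e^{\langle a,y\rangle-4m|a|^2}.$$
Take $y=c\Delta_k$, and take $a$ parallel to $y$ with length $\rho\le\frac12$. Theorem 1 then gives
$$\mathbb E\exp\big(c\rho|\Delta_k|-4m\rho^2\big)\le2e^{CL}.$$
So with probability at least $1-e^{-x}$ we have $\max_k|\Delta_k|\le C(m\rho+(L+x)/\rho)$. Choose $\rho=\min\{\frac12,\sqrt{(L+x)/m}\}$.

**Lower bound.** The bound $cL$ holds for the simple random walk. Indeed, with high probability some block of $\ell=\lceil c\log n\rceil$ Gaussian steps has sum at least $2\ell$, while the signs in that block sum to at most $\ell$. This also settles $m\le2$.

For $m\ge3$, let $X_i$ be a uniformly chosen basis vector minus its mean. Fix a coordinate $j$ and a dyadic interval $I\subset\{1,\dots,n\}$ with $|I|\ge m$. Let $\psi_I$ be the Haar vector of norm one that is positive on the right half of $I$. Summation by parts gives
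$$\sum_k\psi_I(k)\Delta_k(j)=\sqrt{|I|}\,(S-T),\qquad S=\sum_it_iX_i(j),\quad T=\sum_it_iY_i(j),$$
where $(t_i)$ is a tent function of height $\frac12$ supported on $I$.

We have $\mathbb ES^3\ge c|I|/m$ and $\mathbb ET^3=0$, while $\|S\|_4^2+\|T\|_4^2\le C|I|/m$. Since $S^3-T^3=(S-T)(S^2+ST+T^2)$, Cauchy–Schwarz gives $\|S-T\|_2\ge c$. By Bessel's inequality and $n\ge m^2$,
$$\sum_k\mathbb E\Delta_k(j)^2\ge c\sum_I|I|\ge cnL .$$
Summing over $j$ gives $\max_k\mathbb E|\Delta_k|^2\ge cmL$. ∎

### Proof of Theorem 3

For (a) and (b), write the sample as the image, under the marginal quantile functions, of a sample from a copula. This reduces the problem to a law $P$ on $[0,1]^d$ with uniform marginals.

**(a)** Choose $\ell$ with $n\le2^\ell<2n$. Let $\phi(y)$ be the vector of indicators, evaluated at $y$, of all boxes whose sides are dyadic intervals of length at least $2^{-\ell}$. Then $|\phi(y)|^2\le(\ell+1)^d$.

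For $z$ in the grid of mesh $2^{-\ell}$, the box $(0,z]$ is a disjoint union of at most $(\ell+1)^d$ such boxes. Hence
$$1\{y\in(0,z]\}=\langle u_z,\phi(y)\rangle,\qquad|u_z|^2\le(\ell+1)^d .$$
Apply (1), after rescaling, to the vectors $\phi(U_i)-P\phi$ and the directions $u_z$. On the grid, the error is at most $C_dL^d(L+x)$ outside an event of probability $e^{-x}$. Extend the Gaussian grid values to independent bridges $B_i$ by conditional sampling.

It remains to bound oscillations inside grid cells.

- The oscillation of $E_k$ is at most $d$ plus $d$ times the largest number of sample points in a coordinate strip of width $2^{-\ell}$. Each strip count is binomial with mean at most $1$.
- The increments of $\sum_{i\le k}B_i$ have variance at most $n|z-z'|_1$. By Dudley's bound and Gaussian concentration, its oscillation in a given cell is at most $C_d(1+\sqrt y)$ with probability at least $1-e^{-y}$.

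A union bound over strips, cells and $k$ bounds all oscillations by $C_d(L+x)$, outside an event of probability $e^{-x}$. Adjusting constants proves the inequality.

For infinite sequences, use independent couplings on consecutive blocks of lengths $2^{2^j}$, as in [23]. Fix $j_0$, and take $x=2^{\max(j,j_0)}$ in block $j$. Outside an event of probability
$$j_0e^{-2^{j_0}}+\sum_{j\ge j_0}e^{-2^j},$$
the error is at most $C_d(\log k)^{d+1}$ for every $k$ from block $j_0$ onward. This probability tends to zero as $j_0\to\infty$ and does not depend on $P$.

**(b)** We use the first coordinate as time, and we may assume that $n$ is large. Let $M$ be a power of two with $n^4\le M<2n^4$. Cut the cube into $M$ equal slabs along the first coordinate, and let $P_j$ be $P$ conditioned on slab $j$.

Independently for each $j$, let $\mathcal N_j$ be a unit mass at a $P_j$-distributed point with probability $n/M$, and zero otherwise. The sum $\sum_j\mathcal N_j$ can be coupled to equal a Poisson process $\mathcal N$ of intensity $nP$, outside an event of probability $n^2/M\le n^{-2}$.

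Apply (1) to the $M$ centered vectors $\int\phi\,d\mathcal N_j-\frac nMP_j\phi$, where $\phi$ now involves only the last $d-1$ coordinates. Add to the $j$th Gaussian vector an independent term $\frac nMZ_jP_j\phi$. These additions contribute variance at most $1$ at each grid point. They turn the Gaussian vectors into the slab integrals of $\phi$ against a white noise $W$ with control measure $nP$.

Write $\mathcal N(z)$ and $W(z)$ for the masses of $[0,z]$. Treating oscillations as in (a), we get
$$\mathbb P\big(\|\mathcal N-nF-W\|_\infty>C_dL^d\big)\le Cn^{-2}.\tag{12}$$

Let $N$ and $T$ be the total masses of $\mathcal N$ and $W$. Then $W-TF=\sqrt nB$, where $B$ is a $P$-bridge independent of $T\sim N(0,n)$. Put
$$w=L^{3d/2},\qquad A=\{|T|\le w\},\qquad A'=\{|N-n|\le w\}.$$
We have $\mathbb P(A)\ge cw/\sqrt n$, and (12) gives $\mathbb P(A\triangle A')\le C_dL^d/\sqrt n$. So $\mathbb P(\cdot\mid A)$ and $\mathbb P(\cdot\mid A')$ are within $C_dL^{-d/2}$ in total variation. Couple them maximally. Take $B$ from the first and $\mathcal N$ from the second.

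Then $B$ is exactly a $P$-bridge. Outside an event of probability $C_dL^{-d/2}$,
$$\|\mathcal N-NF-\sqrt nB\|_\infty\le C_dL^d .$$
Given $N$, the points of $\mathcal N$, in random order, form an i.i.d. sample. Add or delete $|N-n|\le w$ points to obtain an exact sample of size $n$. This changes $\mathcal N-NF$ by an empirical process of at most $w$ points, whose expected supremum is at most $C_d\sqrt w=C_dL^{3d/4}$. Markov's inequality finishes the proof.

**(c)** Csáki [10] proved that the Brownian sheet $\mathbb W$ on $[0,1]^d$ satisfies
$$-\log\mathbb P(\|\mathbb W\|_{L^2}\le\varepsilon)\asymp\varepsilon^{-2}|\log\varepsilon|^{2d-2}\qquad(\varepsilon\to0).$$
We can write $\mathbb W=B+Z_1F$, with $Z_1$ standard normal and independent of $B$. Together with Anderson's inequality, this gives, for every $h\in L^2$ and small $\varepsilon$,
$$\mathbb P(\|B-h\|_{L^2}\le\varepsilon)\le C\varepsilon^{-1}\exp\big(-c_d'\,\varepsilon^{-2}|\log\varepsilon|^{2d-2}\big).$$

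Round the sample points up to the grid of mesh $n^{-3}$. With probability at least $1-d/n$, no two points share a coordinate strip. In that case rounding changes $E_n$ by at most $d$. The rounded process has at most $n^{3dn}$ possible values.

Put $r=c_dL^{d-3/2}$, which exceeds $d$ for large $n$. A union bound with $\varepsilon=2r/\sqrt n$ gives
$$\mathbb P\big(\|E_n-\sqrt nB\|_\infty\le r\big)\le\frac dn+C\sqrt n\;n^{3dn}\exp\big(-c_d''\,nL/c_d^2\big),$$
where $c_d''$ does not depend on $c_d$. The right side tends to zero if $c_d$ is small enough. ∎

### Proof of Theorem 4

Constants now depend on $A$ and $\nu$. Put $a=\frac12-\frac1\nu$. We bound the unnormalized error by $Cn^aL$.

First replace $\mathcal F$ by an $n^{-1/2}$-net in $L^2(P)$. The resulting differences form a uniformly bounded VC-type class with variances at most $1/n$. The expected suprema of its unnormalized empirical and Gaussian processes are at most $CL$, by [9, Corollary 5.1] and Dudley's bound. So we may assume that $\log|\mathcal F|\le CL$.

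**A factorization on average.** We claim that for every law $Q$ and every $N\ge1$, there are a vector-valued map $\phi$ and vectors $u_f$ with $\langle u_f,\phi\rangle\in\mathcal F$ and
$$|u_f|\le C,\qquad Q|\phi|^2\le CN^{2a},\qquad N\,Q\big(f-\langle u_f,\phi\rangle\big)^2\le N^{2a}.$$

Let $J$ be minimal with $2^J\ge N^{1/\nu}$. Choose $2^{-j}$-nets of $\mathcal F$ in $L^2(Q)$ for $0\le j\le J$. Let $f_J$ be the point of net $J$ nearest to $f$. Let $f_{j-1}$ be the point of net $j-1$ nearest to $f_j$, and put $f_{-1}=0$.

At level $j$ there are at most $C2^{j\nu}$ differences $h=f_j-f_{j-1}$, and each has $Qh^2\le4^{1-j}$. Let $\phi$ list all the functions $h/w_j$, where $w_j^2=2^{-(J-j)(\nu-2)/2}$. Let $u_f$ have entry $w_j$ at the level-$j$ difference belonging to $f$, and zeros elsewhere. Then $\langle u_f,\phi\rangle=f_J$, and summing geometric series proves the claim.

**A pointwise factorization.** Let $\Omega_0$ be the whole space. As long as $N_s=nP(\Omega_s)\ge1$, apply the claim with $Q=P(\cdot\mid\Omega_s)$ and $N=N_s$, obtaining $\phi_s$ and $u_{f,s}$. Let $\Omega_{s+1}$ be the subset of $\Omega_s$ on which $|\phi_s|^2>2Q|\phi_s|^2$. By Markov's inequality, $N_s\le2^{-s}n$. Define
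$$\phi=\bigoplus_s2^{as/2}\,\phi_s1_{\Omega_s\setminus\Omega_{s+1}},\qquad u_f=\bigoplus_s2^{-as/2}u_{f,s}.$$
Then $|\phi|\le Cn^a$ everywhere, and $|u_f|\le C$. The remainder $r_f=f-\langle u_f,\phi\rangle$ satisfies
$$|r_f|\le2,\qquad nPr_f^2\le1+\sum_sN_s^{2a}\le Cn^{2a}.$$

Apply (1) to the vectors $\phi(U_i)-P\phi$, and extend the Gaussian sum to the full process by conditional sampling. The linear parts $\langle u_f,\phi\rangle$ contribute at most $Cn^aL$ in expectation. So do the remainders, by Bernstein's inequality, the Gaussian tail bound and a union bound over $\mathcal F$. ∎

## References

1. R. Alweiss, Y. P. Liu, M. Sawhney. Discrepancy minimization via a self-balancing walk. *STOC* 2021.
2. L. Ambrosio, N. Gigli, G. Savaré. *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed. Birkhäuser, 2008.
3. W. Banaszczyk. Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. *Random Structures Algorithms* 12 (1998).
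4. J. Beck. Lower bounds on the approximation of the multivariate empirical process. *Z. Wahrsch. Verw. Gebiete* 70 (1985).
5. A. Bonami. Étude des coefficients de Fourier des fonctions de $L^p(G)$. *Ann. Inst. Fourier* 20 (1970).
6. N. Castelle. Improvement of two Hungarian bivariate theorems. arXiv:0906.3952.
7. M. D. Cattaneo, R. P. Masini, W. G. Underwood. Higher-order Yurinskii coupling. arXiv:2611.41795.
8. S. Chatterjee. A new approach to strong embeddings. *Probab. Theory Related Fields* 152 (2012).
9. V. Chernozhukov, D. Chetverikov, K. Kato. Gaussian approximation of suprema of empirical processes. *Ann. Statist.* 42 (2014).
10. E. Csáki. On small values of the square integral of a multiparameter Wiener process. In *Statistics and Probability (Visegrád, 1982)*. Reidel, 1984.
11. J. Dedecker, F. Merlevède, E. Rio. Strong approximation of the empirical distribution function for absolutely regular sequences in $\mathbb R^d$. *Electron. J. Probab.* 19 (2014), no. 9.
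12. U. Einmahl. Extensions of results of Komlós, Major, and Tusnády to the multivariate case. *J. Multivariate Anal.* 28 (1989).
13. M. Fathi. Higher-order Stein kernels for Gaussian approximation. *Studia Math.* 256 (2021).
14. J. Komlós, P. Major, G. Tusnády. An approximation of partial sums of independent RV's, and the sample DF, I and II. *Z. Wahrsch. Verw. Gebiete* 32 (1975) and 34 (1976).
15. M. Ledoux, I. Nourdin, G. Peccati. Stein's method, logarithmic Sobolev and transport inequalities. *Geom. Funct. Anal.* 25 (2015).
16. P. Massart. Strong approximation for multivariate empirical and related processes, via KMT constructions. *Ann. Probab.* 17 (1989).
17. J. Matoušek, A. Nikolov, K. Talwar. Factorization norms and hereditary discrepancy. *Int. Math. Res. Not.* (2020).
18. F. Mies, A. Steland. Sequential Gaussian approximation for nonstationary time series in high dimensions. arXiv:2203.03237.
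19. E. Nelson. The free Markoff field. *J. Funct. Anal.* 12 (1973).
20. E. Rio. Local invariance principles and their application to density estimation. *Probab. Theory Related Fields* 98 (1994).
21. A. I. Sakhanenko. Rate of convergence in the invariance principle for variables with exponential moments that are not identically distributed. *Trudy Inst. Mat. (Novosibirsk)* 3 (1984).
22. G. Tusnády. A remark on the approximation of the sample DF in the multidimensional case. *Period. Math. Hungar.* 8 (1977).
23. I. Waudby-Smith, M. Larsson, A. Ramdas. Nonasymptotic and distribution-uniform Komlós–Major–Tusnády approximation. arXiv preprint, 2025.
24. A. Yu. Zaitsev. Estimates for the strong approximation in multidimensional central limit theorem. *Proc. ICM 2002*; arXiv:math/0304373.
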